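\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Kummer rigidity for non-resonant automorphisms]
{Kummer Rigidity for Non-resonant Automorphisms of Compact K\"ahler Manifolds}
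\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an automorphism of a compact K\"ahler manifold $X$ of dimension $n\geq3$, with dynamical degrees $\lambda_p$. Suppose that $\lambda_1>\lambda_2$, or that no product of fewer than $n$ of the ratios $\lambda_p/\lambda_{p-1}$ equals one. Using a Bogomolov inequality for unstable bundles and its equality case, we prove that $X$ is a modification of a finite quotient of a torus and that $f$ comes from the torus. In particular, every automorphism of a K\"ahler threefold with $\lambda_1\neq\lambda_2$ is a Kummer example. We also solve, for $n\geq3$, the problem of Dinh and Sibony on abelian groups of maximal dynamical rank, including the rationally connected case.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$, and let $f$ be a holomorphic automorphism of $X$. For $0\leq p\leq n$, the dynamical degree
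\begin{equation}
 \lambda_p=\lambda_p(f)=\lim_{k\to\infty}\Big(\int_X f^{k*}\omega^p\wedge\omega^{n-p}\Big)^{1/k}
\end{equation}
is the spectral radius of $f^*$ on $H^{p,p}(X,\R)$. We have $\lambda_0=\lambda_n=1$ and $\lambda_p(f^{-1})=\lambda_{n-p}(f)$, and $f$ has positive entropy exactly when $\lambda_1>1$. The sequence $(\lambda_p)$ is log-concave, so the \emph{multipliers} $\nu_p=\lambda_p/\lambda_{p-1}$ satisfy
\begin{equation}
 \nu_1\geq\cdots\geq\nu_n>0,\qquad \nu_1\cdots\nu_n=1.
\end{equation}
By a \emph{resonance} we mean a relation
\begin{equation}\label{resonance}
 \nu_{i_1}\cdots\nu_{i_k}=1,\qquad 1\leq k\leq n-1,
\end{equation}
in which indices may be repeated. The pair $(X,f)$ is a \emph{Kummer example} if $X$ is bimeromorphic to the quotient of a complex torus by a finite group in such a way that $f$ is induced by an automorphism of the torus.

Surfaces carry many automorphisms of positive entropy that are not Kummer examples. In dimension three such maps are hard to find unless they preserve a fibration, which forces $\lambda_1=\lambda_2$. Oguiso and Truong (\cite{OT}) gave rational and Calabi-Yau examples with $\lambda_1\neq\lambda_2$, all of Kummer type. To our knowledge it has remained open whether there are any others; see \cite{Ogu14} for the problem of finding examples, and \cite{Les,Tru} for obstructions on various classes of threefolds. In higher dimensions, Kummer structures have been obtained under stronger assumptions. Cantat (\cite{Can}) treated Anosov automorphisms of codimension one of projective manifolds, and Cantat and Zeghib (\cite{CZ}) treated actions of lattices of rank $n-1$. Dinh and Sibony (\cite{DS}) showed that an abelian group of automorphisms whose nontrivial elements have positive entropy has rank at most $n-1$, and raised the problem of describing the case of equality (see also \cite{Din}). D.-Q. Zhang (\cite{Zha16}) solved it for projective manifolds, and Zhong (\cite{Zho}) for K\"ahler threefolds, when $X$ is not rationally connected or under assumptions on the periodic subvarieties.

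We show that a numerical condition on a single automorphism is enough.

\begin{theorem}\label{main}
Let $f$ be an automorphism of a compact K\"ahler manifold $X$ of dimension $n\geq3$. Assume one of the following conditions.
\begin{enumerate}[label=\textup{(\Alph*)}]
 \item\label{A} $\lambda_1>\lambda_2$.
 \item\label{B} The multipliers of $f$ have no resonance.
\end{enumerate}
Then there are a complex torus $A$, a finite group $\Gamma$ acting on $A$ freely outside a finite set, and a bimeromorphic morphism
\begin{equation}
 X\longrightarrow A/\Gamma
\end{equation}
which is an isomorphism over the complement of a finite set. Every automorphism of $X$ commuting with $f$, and in particular $f$ itself, descends to $A/\Gamma$ and lifts to $A$.
\end{theorem}

\begin{remark}
The theorem fails for $n=2$, where every automorphism of positive entropy satisfies both conditions. The strict inequality in \ref{A} is also needed, as the product of a non-Kummer surface automorphism with the identity of a curve shows. We do not know whether, for $n\geq4$, excluding only the relations \eqref{resonance} with $k\leq2$ already makes $(X,f)$ a Kummer example.
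\end{remark}

The two problems above are settled by the following consequences.

\begin{corollary}\label{threefold}
Every automorphism of a compact K\"ahler threefold $X$ with $\lambda_1\neq\lambda_2$ is a Kummer example. If moreover $X$ is a simply connected Calabi-Yau threefold, then it is the crepant resolution of $C^3/\Z_3$, where $C$ is the Fermat cubic curve, or of $J/\Z_7$, where $J$ is the Jacobian of the Klein quartic.
\end{corollary}

\begin{corollary}\label{maxrank}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq3$. Let $G\cong\Z^{n-1}$ be a subgroup of $\Aut(X)$ whose nontrivial elements have positive entropy. Then there is a morphism $X\to A/\Gamma$ as in Theorem \ref{main} such that every element of $G$ descends to $A/\Gamma$ and lifts to $A$.
\end{corollary}

As in \cite{CZ,Zha16}, the starting point is that the Chern classes of $X$ are invariant, and hence vanish against a suitable nef and big class. Yau's characterization of tori and its singular versions do not apply at this stage: $X$ may be uniruled, its cotangent bundle is not known to be semistable, and the space on which the class becomes positive is not known to have log terminal singularities. We use instead the approach of C. Zhang and X. Zhang (\cite{ZZ}) to the sharp generalized Bogomolov inequality. For an arbitrary bundle, approximate critical Hermitian structures express the curvature energy through Chern numbers and the Harder-Narasimhan type, and when this energy tends to zero no bubbling can occur. We extend the Bogomolov inequality for unstable bundles to degenerate mixed polarizations adapted to $f$. Its equality case then yields first semistability, and afterwards a holomorphic one-form with flat unitary coefficients.

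Section 2 constructs the nef and big class. Section 3 contains the inequality and the proof of semistability. Theorem \ref{main} and its corollaries are proved in Section 4.

\section{Periodic subvarieties and a nef and big class}

Let $g$ be an automorphism of a compact K\"ahler manifold $(Z,\omega)$ of dimension $d$. A \emph{subvariety} is an irreducible closed analytic subset of positive dimension. Modifications and resolutions are always taken to be compact K\"ahler manifolds. Resolutions and principalizations can be chosen equivariant (\cite{Wlo}).

A class in $H^{1,1}(Z,\R)$ is \emph{big on} a subvariety $V$, or \emph{vanishes on} $V$, if its pull-back to a resolution of $V$ is big, or zero. Pull-back by a surjective morphism of compact K\"ahler manifolds is injective. So vanishing can be tested on any such manifold mapping onto $V$, and it passes to the subvarieties of $V$. We use the following standard facts (\cite{DP}).
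\begin{enumerate}[label=\textup{(P\arabic*)}]
 \item\label{P1} The classes big on $V$ form an open convex cone containing the K\"ahler cone.
 \item\label{P2} A class big on $V$ is big on each subvariety of $V$ not contained in a certain proper analytic subset of $V$.
 \item\label{P3} A class that is big or vanishes on each subvariety is nef. A class that is big on each subvariety is K\"ahler.
\end{enumerate}
For \ref{P2}, restrict a K\"ahler current with analytic singularities. For \ref{P3}, recall that a nef class with positive volume on every subvariety is K\"ahler.

For a finite set $S\subset\R_{>0}$, let $W_S\subset H^{1,1}(Z,\R)$ be the largest $g^*$-invariant subspace on which all eigenvalues have modulus in $S$. Equivariant maps pull $W_S$ back into $W_S$. The space does not change when $g$ and the elements of $S$ are raised to the same power, so we pass to iterates without comment. Since $g^*$ is trivial in top degree, for $c\in H^{d-k,d-k}(Z,\R)$ with $g^*c=tc$, $t>0$, and for $w_i\in W_{\{s_i\}}$, we have
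\begin{equation}\label{weights}
 c\cdot w_1\cdots w_k\neq0\quad\Longrightarrow\quad t\,s_1\cdots s_k=1.
\end{equation}

Lemmas \ref{big} and \ref{allsub} below are K\"ahler versions of results of Xie (\cite{Xie}) on the big and ample spectra of endomorphisms of projective varieties. Both rest on the following observation. Let $K_0$ be the compact convex set of linear forms $\ell$ on $H^{1,1}(Z,\R)$ which are nonnegative on the K\"ahler cone and satisfy $\ell(\omega)=1$.

\begin{lemma}\label{PF}
Let $K\subset K_0$ be compact, with $\R_{>0}K$ invariant under $g$. If no class in $W_S$ is positive on all of $K$, then the convex hull of $K$ contains a form $\ell$ with $\ell\circ g^*=\tau\ell$ for some $\tau\in\R_{>0}\setminus S$.
\end{lemma}

\begin{proof}
By separation, the convex hull of $K$ meets $W_S^\perp$. Brouwer's theorem, applied to $\ell\mapsto(\ell\circ g^*)/\ell(g^*\omega)$ on the intersection, gives an eigenvector $\ell$ with eigenvalue $\tau>0$. It is nonzero on $W_{\{\tau\}}$ and zero on $W_S$, so $\tau\notin S$.
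\end{proof}

\begin{lemma}\label{big}
If $\Sigma$ is the set of multipliers of $g$, then $W_\Sigma$ contains a big class.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{PF} gives $\ell\in K_0$, nonnegative on big classes, with eigenvalue $\tau\notin\Sigma$. The numbers $b_j=\tau^{-j}\lambda_j(g)$ attain their maximum at a single index $p$. Consider the K\"ahler classes $\beta_k=\tau^{-k}g^{k*}\omega+\tau^kg^{-k*}\omega$. Keeping one term of the binomial expansion, we get
\begin{equation}
 \beta_k^d\geq\tau^{k(d-2p)}\,g^{2k*}\omega^p\cdot\omega^{d-p}=\tau^{kd}b_p^{2k}e^{o(k)}.
\end{equation}
The norms of $g^{k*}\omega^j$ and $g^{-k*}\omega^{d-1-j}$ are at most $\lambda_j^ke^{o(k)}$ and $\lambda_{j+1}^ke^{o(k)}$. Hence
\begin{equation}
 \beta_k^{d-1}\cdot\omega\leq\tau^{kd}e^{o(k)}\max_j\,(b_jb_{j+1})^k.
\end{equation}
So $\beta_k^d>3d\,\beta_k^{d-1}\cdot\omega$ for large $k$, and $\beta_k-3\omega$ is big by Popovici's criterion (\cite{Pop}). This contradicts $\ell(\beta_k-3\omega)=-1$.
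\end{proof}

\begin{lemma}\label{allsub}
Let $B\subsetneq Z$ be an invariant analytic subset, possibly empty. Suppose that for each periodic subvariety $V\not\subset B$, including $V=Z$, some class in $W_S$ is big on $V$. Then the classes in $W_S$ that are big on every subvariety $V\not\subset B$ form a nonempty invariant convex cone, which is open in $W_S$.
\end{lemma}

\begin{proof}
Let $K_V\subset K_0$ consist of the forms that are nonnegative on all classes big on $V$. By \ref{P1}, a class is big on $V$ if and only if it is positive on $K_V$. Set $K=\bigcup_{V\not\subset B}K_V$.

We claim that $K$ is compact. Let $\ell_i\in K_{V_i}$ converge to $\ell$, and choose a minimal analytic set $V$ that contains $V_i$ for infinitely many $i$. It is irreducible and not contained in $B$, and each proper analytic subset of $V$ contains $V_i$ for only finitely many $i$. So $\ell\in K_V$ by \ref{P2}.

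It remains to find a class in $W_S$ that is positive on $K$. If there is none, take $\ell$ and $\tau$ from Lemma \ref{PF}. Write $\ell=\sum a_i\ell_i$ with $a_i>0$ and $\ell_i\in K$, say $\ell_1\in K_V$. For every K\"ahler class $\beta$ and every $k\in\Z$,
\begin{equation}
 0\leq a_1\tau^{-k}\ell_1(g^{k*}\beta)\leq\ell(\beta).
\end{equation}
Thus $\tau^{-k}\ell_1\circ g^{k*}$ is bounded for $k\in\Z$. Since $\tau\notin S$, the form $\ell_1$ vanishes on $W_S$. Consequently no class in $W_S$ is big on $V$, nor on any $g^k(V)$. Let $V'\supset V$ be an irreducible component of the Zariski closure of $\bigcup_{k\in\Z} g^k(V)$. It is periodic and not contained in $B$, and the $g^k(V)$ contained in it have Zariski dense union. By \ref{P2}, no class in $W_S$ is big on $V'$, contrary to the hypothesis.
\end{proof}

The next two lemmas control the dynamics on periodic subvarieties.

\begin{lemma}\label{divisor}
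Let $V\subsetneq Z$ be a periodic subvariety and $\beta$ a big class. After replacing $g$ by an iterate, there are an equivariant modification $\sigma:Z'\to Z$, a smooth invariant prime divisor $H\subset Z'$ with $\sigma(H)=V$, and $t\geq0$, such that $(\sigma^*\beta-t[H])|_H$ is big. If $\lambda_1(g|_H)=1$, then $W_{\{s\}}$ vanishes on $V$ for every $s\neq1$.
\end{lemma}

\begin{proof}
Principalize the ideal of $V$ equivariantly, and let $H$ be a component of $\sigma^{-1}(V)$ dominating $V$. Choose a K\"ahler current $T\in\sigma^*\beta$ with analytic singularities, and let $t$ be its generic Lelong number along $H$. Then $T-t[H]$ restricts to a K\"ahler current on $H$. If $\lambda_1(g|_H)=1$, then all dynamical degrees of $g^{\pm1}|_H$ equal one. So all eigenvalues on $H^{1,1}(H,\R)$ have modulus one, which gives the last assertion.
\end{proof}

\begin{lemma}\label{zeroentropy}
Suppose that no product of $k$ elements of $S$, with $1\leq k\leq d$ and repetitions allowed, equals one. If $W_{S\cup\{1\}}$ contains a big class, then $\lambda_1(g)=1$.
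\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. Let $V\subsetneq Z$ be periodic. The divisor $H$ of Lemma \ref{divisor} carries a big class in $W_{S\cup\{1\}}$, so $\lambda_1(g|_H)=1$ by induction. Therefore $\omega$ agrees on $V$ with its component in $W_{\{1\}}$, and this component is big on $V$. By Lemma \ref{allsub} with $B=\emptyset$ and by \ref{P3}, the space $W_{S\cup\{1\}}$ contains a K\"ahler class $\beta$.

Since $\lambda_1(g)$ is the growth rate of $g^{k*}\beta$, it belongs to $S\cup\{1\}$. Let $c\neq0$ be a nef class with $g^*c=\lambda_1(g)c$, which exists by the Perron-Frobenius theorem for cones. Then $c\cdot\beta^{d-1}>0$, and \eqref{weights} gives $\lambda_1(g)s_1\cdots s_{d-1}=1$ for some $s_i\in S\cup\{1\}$. By the assumption on $S$, every factor equals one.
\end{proof}

From now on $(X,f)$ satisfies the hypotheses of Theorem \ref{main}. Let $\Sigma$ be the set of multipliers of $f$ and put $W=W_\Sigma$. Condition \ref{A} means that $\nu_1>1>\nu_2$, so $1\notin\Sigma$ in both cases.

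\begin{proposition}\label{structure}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item\label{s1} If $c\in H^{p,p}(X,\R)$ is $f^*$-invariant and $1\leq p\leq n-1$, then $c\cdot w_1\cdots w_{n-p}=0$ for all $w_i\in W$.
 \item\label{s2} The union $B$ of all periodic subvarieties $V\neq X$ is a proper analytic subset, and $W$ vanishes on every subvariety of $B$.
 \item\label{s3} There is a nonempty invariant convex cone $\cC$, open in $W$, which consists of nef and big classes. For each $\alpha\in\cC$ there is a modification $\pi:\hat X\to X$, biholomorphic over $U=X\setminus B$, with
 \begin{equation}\label{kodaira}
  \pi^*\alpha=[\kappa]+[D],\qquad D=\sum a_iD_i,\qquad a_i\in\mathbb Q_{>0}.
 \end{equation}
 Here $\kappa$ is a K\"ahler form and $\bigcup D_i=\pi^{-1}(B)$ has simple normal crossings.
 \item\label{s4} There is a morphism $X\to Y$ onto a normal compact complex space which maps $U$ biholomorphically onto the complement of a finite set and contracts each connected component of $B$ to a point.
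\end{enumerate}
\end{proposition}

\begin{proof}
In case \ref{B}, statement \ref{s1} follows from \eqref{weights}. In case \ref{A} we may assume $w_i\in W_{\{s_i\}}$ with $s_i\in\Sigma$. By \eqref{weights}, the product can be nonzero only if some $s_i$ equals $\nu_1=\lambda_1$. But then $c\cdot w_i=0$, because $\lambda_1>\lambda_2\geq\lambda_{p+1}$.

Let $V\neq X$ be periodic. Apply Lemma \ref{divisor} to a big class $\beta\in W$, which exists by Lemma \ref{big}. In case \ref{B}, Lemma \ref{zeroentropy} with $S=\Sigma$ shows that $\lambda_1(f|_H)=1$. In case \ref{A}, let $w\in W_{\{\nu_1\}}$. Dynamical degrees are bimeromorphic invariants, so $\sigma^*w\cdot[H]=0$ as above. Since $\dim H\geq2$, the Hodge index theorem gives $\sigma^*w|_H=0$. Hence Lemma \ref{zeroentropy} applies to $H$ with $S=\{\nu_2,\dots,\nu_n\}\subset(0,1)$, and again $\lambda_1(f|_H)=1$. In both cases $W$ vanishes on $V$. By \ref{P2} for $\beta$, the Zariski closure of the union of all such $V$ is a proper subset of $X$. Its components are themselves periodic subvarieties, and \ref{s2} follows.

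Let $\cC$ be the cone given by Lemma \ref{allsub} for this $B$. A class $\alpha\in\cC$ is nef by \ref{P3}, and the subvarieties on which it has zero volume are exactly those contained in $B$. By the theorem of Collins and Tosatti (\cite{CT}), $\alpha$ contains a K\"ahler current with analytic singularities whose singular set is $B$. Resolving these singularities, and perturbing by a small divisor supported over $B$, we obtain \eqref{kodaira}. Now \ref{s2} gives
\begin{equation}\label{negative}
 \pi^*w|_{D_i}=0\quad(w\in W),\qquad -[D]|_{D_i}=[\kappa]|_{D_i}.
\end{equation}
So a multiple of $-D$ is ample on the support of $D$. By Grauert's criterion (\cite{Gra}), the connected components of this support can be contracted to normal points. The contraction factors through $X$, which proves \ref{s4}.
\end{proof}

\section{The generalized Bogomolov inequality and semistability}

Let $(Z,\omega)$ be a compact K\"ahler manifold of dimension $n$ and $E$ a holomorphic vector bundle of rank $r$. Set
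\begin{equation}
 \Delta(E)=2c_2(E)-\frac{r-1}{r}c_1(E)^2=\frac{c_1(E)^2}{r}-2\ch_2(E).
\end{equation}
We need the following consequence of the existence of $L^p$-approximate critical Hermitian structures.

\begin{theorem}[{\cite[Theorem 1.3]{LZZ}, \cite[Section 2]{ZZ}}]\label{critical}
Let $\eta$ be a Gauduchon metric on $Z$, of volume $V_\eta$. Let $\mu$ be the slope of $E$, and let $\mu_i$, $r_i$ be the slopes and ranks of its Harder-Narasimhan quotients, computed with $\eta^{n-1}/(n-1)!$. Then there are Hermitian metrics $h_k$ on $E$ with $\tr\Lambda_\eta F_{h_k}$ constant, whose trace-free curvatures $F_{h_k}^\perp$ satisfy
\begin{equation}
 \lim_{k\to\infty}\norm{\Lambda_\eta F_{h_k}^\perp}_{L^2(h_k,\eta)}^2
 =\frac{4\pi^2}{V_\eta}\sum_i r_i(\mu_i-\mu)^2.
\end{equation}
\end{theorem}

Call $\theta\in H^{n-1,n-1}(Z,\R)$ \emph{movable} if it is nonnegative on pseudoeffective classes, and put $\mu_\theta(\mathcal F)=c_1(\mathcal F)\cdot\theta/\rk\mathcal F$. There is a constant $C$ such that $C\omega-c_1(\mathcal F)$ is pseudoeffective for every subsheaf $\mathcal F\subset E$. So the maximal slope satisfies
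\begin{equation}\label{mumax}
 \mu_{\max,\theta+\theta'}(E)\leq\mu_{\max,\theta}(E)+C\,\omega\cdot\theta'
\end{equation}
for movable $\theta$ and $\theta'$, and the Harder-Narasimhan filtration with respect to $\theta$ exists by the usual argument (see \cite{GKP}).

On a suitable modification $\sigma:Z'\to Z$, this filtration induces a filtration of $\sigma^*E$ by subbundles. The quotient bundles $G_i$, of ranks $r_i$, are $\sigma^*\theta$-semistable, and their slopes are the Harder-Narasimhan slopes of $E$. We omit $\sigma^*$ from the notation for classes, and set
\begin{equation}
 x_i=\frac{c_1(G_i)}{r_i}-\frac{c_1(E)}{r}\in H^{1,1}(Z',\R).
\end{equation}
Additivity of the Chern character gives
\begin{equation}\label{additive}
 \sum_i r_ix_i=0,\qquad \Delta(E)+\sum_i r_ix_i^2=\sum_i\Delta(G_i).
\end{equation}

Following D.-Q. Zhang (\cite{Zha09}), we call a sequence $T_0=1,T_1,\dots,T_j$ with $T_i\in H^{i,i}(Z,\R)$ \emph{quasi-nef} if each $T_{i+1}$ lies in the closure of $T_i\cdot\operatorname{Nef}(Z)$. We say that $\Omega\in H^{n-2,n-2}(Z,\R)$ is \emph{admissible} if
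\begin{equation}\label{admissible}
 \Omega=T_j\,\gamma_1\cdots\gamma_{n-2-j}
\end{equation}
for a quasi-nef sequence and nef classes $\gamma_i$. Admissibility is preserved by modifications. Such an $\Omega$ is a limit of products of K\"ahler classes. Hence $\alpha\Omega$ is movable for nef $\alpha$, and the form $q(x,y)=xy\Omega$ has at most one positive eigenvalue. We write $q(x)=q(x,x)$.

For products of nef divisors on a projective manifold, the next inequality goes back to Langer (\cite{Lan}). For stable bundles and products of K\"ahler classes, see \cite{CW}.

\begin{proposition}\label{bogomolov}
Let $\Omega$ be admissible and let $\alpha$ be nef, with $\alpha^2\Omega>0$. For any holomorphic vector bundle $E$, the classes $x_i$ associated with $\theta=\alpha\Omega$ satisfy
\begin{equation}\label{GB}
 \Delta(E)\cdot\Omega+\sum_i r_i\,x_i^2\cdot\Omega\geq0.
\end{equation}
\end{proposition}

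\begin{proof}
The proof is by induction on the rank, for all $Z$, $\Omega$ and $\alpha$ at once. If $E$ is not semistable, then \eqref{GB} follows from \eqref{additive} and the induction hypothesis for the $G_i$. So for each pair $(\alpha,\Omega)$ it suffices to show that $\Delta(E)\cdot\Omega\geq0$ when $E$ is semistable.

First let $\alpha$ be a K\"ahler form and $\Omega$ a product of K\"ahler forms. Then $\alpha\wedge\Omega=\eta^{n-1}$ for a balanced metric $\eta$. For every real $(1,1)$-form $\phi$, Alexandrov's inequality for mixed discriminants gives, pointwise,
\begin{equation}
 \phi^2\wedge\Omega\leq\Big(\frac{\phi\wedge\alpha\wedge\Omega}{\alpha^2\wedge\Omega}\Big)^2\alpha^2\wedge\Omega
 \leq C(\Lambda_\eta\phi)^2\eta^n.
\end{equation}
Apply this to the components of $\sqrt{-1}F_h^\perp$ in an orthonormal basis of Hermitian endomorphisms. The Chern-Weil formula yields
\begin{equation}
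 4\pi^2\Delta(E)\cdot\Omega=\int_Z\tr(F_h^\perp\wedge F_h^\perp)\wedge\Omega\geq-C\norm{\Lambda_\eta F_h^\perp}_{L^2}^2,
\end{equation}
with $C$ independent of the metric $h$. We conclude by Theorem \ref{critical}.

Next suppose that \eqref{GB} is known for pairs $(\alpha_\eps,\Omega_\eps)\to(\alpha,\Omega)$ such that $\alpha_\eps\Omega_\eps-\alpha\Omega$ is movable, and let $E$ be $\alpha\Omega$-semistable. By \eqref{mumax}, the corresponding classes $x_{i,\eps}$ satisfy $\max_i|x_{i,\eps}\alpha_\eps\Omega_\eps|\to0$. By the Hodge index inequality,
\begin{equation}
 \Delta(E)\cdot\Omega_\eps\geq-\sum_i r_{i,\eps}\frac{(x_{i,\eps}\alpha_\eps\Omega_\eps)^2}{\alpha_\eps^2\Omega_\eps}\longrightarrow0.
\end{equation}
So \eqref{GB} holds for $(\alpha,\Omega)$.

We use this to induct on the index $j$ in \eqref{admissible}. For $j=0$, add $\eps\omega$ to $\alpha$ and to each $\gamma_i$. For $j\geq1$, replace $T_j$ by $T_j+\eps T_{j-1}\omega$. The image of the K\"ahler cone under multiplication by $T_{j-1}$ is an open convex cone in $T_{j-1}\cdot H^{1,1}(Z,\R)$, and its closure contains $T_j$. Therefore $T_j+\eps T_{j-1}\omega$ is the product of $T_{j-1}$ with a K\"ahler class, and the case $j-1$ applies.
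\end{proof}

When the discriminant vanishes, a change of polarization can destabilize $E$ only in a very special way.

\begin{lemma}\label{wall}
Let $\Omega$ and $\alpha$ be as in Proposition \ref{bogomolov}. Let $\gamma\in H^{1,1}(Z,\R)$ be such that $\gamma\Omega$ is movable, $q(\gamma)\geq0$ and $q(\alpha,\gamma)>0$. Suppose that $E$ is $\gamma\Omega$-semistable and $\Delta(E)\cdot\Omega=0$. Then each class $x_i$ associated with $\alpha\Omega$ lies in $\R\gamma+\ker q\subset H^{1,1}(Z',\R)$.
\end{lemma}

\begin{proof}
Put $e_i=q(x_i,\alpha)$, $g_i=q(x_i,\gamma)$ and $b=q(\alpha,\gamma)$. The $e_i$ are decreasing. By semistability, the partial sums of the sequence $(r_ig_i)$ are nonpositive, and the total sum is zero. Summation by parts gives $\sum r_ie_ig_i\leq0$.

Since $q$ has exactly one positive eigenvalue, it is nonpositive on $\gamma^\perp$, and its null vectors in $\gamma^\perp$ lie in $\R\gamma+\ker q$. Applying this to $x_i-(g_i/b)\alpha$ and using \eqref{GB}, we find
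\begin{equation}
 0\leq\sum_i r_iq(x_i)\leq\frac2b\sum_i r_ie_ig_i-\frac{q(\alpha)}{b^2}\sum_i r_ig_i^2\leq0.
\end{equation}
So all $g_i$ vanish. Then each $q(x_i)$ is nonpositive, hence zero, and the lemma follows.
\end{proof}

We return to $(X,f)$ and fix $\alpha\in\cC$.

\begin{proposition}\label{semistable}
The cotangent bundle $E=\Omega_X^1$ is $\alpha^{n-1}$-semistable, and $c_1(E)\cdot\alpha^{n-1}=\ch_2(E)\cdot\alpha^{n-2}=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{structure}\ref{s1}, the classes $c_1(E)$, $\ch_2(E)$ and $\Delta(E)$ vanish against all products of elements of $W$ of complementary degree. This uses $n\geq3$. Write $m(\theta)=\mu_{\max,\theta}(E)$. Since $f^*E\cong E$, we have $m(f^*\theta)=m(\theta)$.

We first construct a quasi-nef sequence $T_0=1,T_1,\dots,T_{n-1}$ with
\begin{equation}\label{flag}
 T_{j+1}\in T_j\cdot W,\qquad f^*T_j=t_jT_j,\qquad t_{j+1}/t_j\in\Sigma,\qquad T_j\alpha^{n-j}>0.
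\end{equation}
Given $T_j$, the closure of $T_j\cdot\cC$ is a nonzero invariant convex cone in $T_j\cdot W$. It consists of classes of closed positive currents, so it contains no line. Let $T_{j+1}$ be an eigenvector in this cone. Its eigenvalue is positive, and therefore lies in $t_j\Sigma$. By \eqref{kodaira} and \eqref{negative},
\begin{equation}
 T_{j+1}\alpha^{n-j-1}=\pi^*T_{j+1}\cdot\kappa^{n-j-1}>0.
\end{equation}

Set $\theta_j=T_j\alpha^{n-1-j}$. We prove by descending induction that $E$ is $\theta_j$-semistable. From $T_{n-1}\alpha>0$ and \eqref{weights} we get $t_{n-1}\neq1$. Since $m(\theta_{n-1})=t_{n-1}m(\theta_{n-1})$, this gives $m(\theta_{n-1})=0$.

Now let $j\leq n-2$, and assume that $E$ is $\theta_{j+1}$-semistable. Write $T_{j+1}=T_j\gamma$ with $\gamma\in W$, and put $\Omega=T_j\alpha^{n-2-j}$. Then $\theta_j=\alpha\Omega$, $\theta_{j+1}=\gamma\Omega$, and both $q(\alpha)$ and $q(\alpha,\gamma)$ are positive. Choosing $\gamma_l\in\cC$ with $T_j\gamma_l\to T_j\gamma$, we also see that $q(\gamma)=\lim_l\lim_{l'}q(\gamma_l,\gamma_{l'})\geq0$. By Lemma \ref{wall}, there is $c\in\R$ such that $y=x_1-c\gamma\in\ker q$. We claim that
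\begin{equation}\label{kernel}
 y\,T_j\,\alpha_1\cdots\alpha_{n-2-j}=0\quad\text{in }H^{n-1,n-1}(Z',\R),\qquad\text{for all }\alpha_i\in\cC.
\end{equation}
This holds when all $\alpha_i$ equal $\alpha$, so it suffices to show that it survives a change of one factor, say $\alpha_1$. For $v\in W$, let $q_v$ be the form defined by $T_j(\alpha_1+v)\alpha_2\cdots\alpha_{n-2-j}$, and suppose that $y\in\ker q_0$. For small $v$, the form $q_v$ has at most one positive eigenvalue. Also $q_v(\alpha_1)>0$ by \eqref{flag}, since each class in $\cC$ is the sum of a nef class and a positive multiple of $\alpha$. As $q_v(y,\alpha_1)=q_0(y,\alpha_1+v)=0$, we have $q_v(y)\leq0$, with equality only if $y\in\ker q_v$. But $q_v(y)$ is linear in $v$, so it vanishes. Hence $y\in\ker q_v$ for small $v$, and then for all $v$. This proves \eqref{kernel}.

In particular, $x_1$ and $c\gamma$ have the same product with $T_j(f^{k*}\alpha)^{n-1-j}=t_j^{-k}f^{k*}\theta_j$, for every $k\in\Z$. Since $x_1\cdot f^{k*}\theta_j$ is the $f^{k*}\theta_j$-slope of a subsheaf of $E$, we obtain
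\begin{equation}
 c\,t_{j+1}^{-k}\,q(\alpha,\gamma)=t_j^{-k}\,x_1\cdot f^{k*}\theta_j\leq t_j^{-k}\,m(\theta_j).
\end{equation}
As $t_{j+1}\neq t_j$, this forces $c\leq0$. Therefore $m(\theta_j)=x_1\cdot\theta_j=c\,q(\alpha,\gamma)\leq0$, and $E$ is $\theta_j$-semistable. The case $j=0$ is the proposition.
\end{proof}

\section{The flat limit and the torus cover}

We keep the notation of Proposition \ref{structure}. Flatness in the equality case for nef and big classes is also studied in \cite{Jin}. We only need the following statement, which we prove by the no-bubbling argument of \cite{ZZ}.

\begin{proposition}\label{flat}
There are a unitary flat bundle $E_\infty$ on $U$ and a nonzero holomorphic map $u:E_\infty\to\Omega_U^1$.
\end{proposition}

\begin{proof}
Let $E=\pi^*\Omega^1_X$. Choose $\eps_j\downarrow0$, and an exhaustion $U_0\Subset U_1\Subset\cdots$ of $U$ by connected smooth domains. The class $(1-\eps_j)\pi^*\alpha+\eps_j[\kappa]$ contains a K\"ahler form $\omega_j'$, and also the current
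\begin{equation}
 \kappa+(1-\eps_j)[D]=\omega'_j+dd^c\psi_j.
\end{equation}
Replace $\psi_j$ by its regularized maximum with a very negative constant. This gives a K\"ahler form $\omega_j$ on $\hat X$, in the same class, with $\omega_j=\kappa$ on $U_j$.

The bundle $E$ need not be $\omega_j$-semistable. However, by Proposition \ref{semistable} and \eqref{mumax}, its Harder-Narasimhan slopes with respect to $\omega_j$ tend to zero, while the volume has a positive limit. Theorem \ref{critical} therefore gives metrics for which $\norm{\Lambda_{\omega_j}F}_{L^2}\to0$. Run the Hermitian-Yang-Mills flow from each of them. It exists for all time, and $|\Lambda_{\omega_j}F|^2$ is a subsolution of the heat equation (\cite{Don}). So for large time its supremum is at most its initial average plus $1/j$. We obtain metrics $h_j$ with $\sup_{\hat X}|\Lambda_{\omega_j}F_{h_j}|\to0$. By the Chern-Weil formula and Proposition \ref{semistable},
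\begin{equation}
 \norm{F_{h_j}}_{L^2}^2=\norm{\Lambda_{\omega_j}F_{h_j}}_{L^2}^2-8\pi^2\int_{\hat X}\ch_2(E)\wedge\frac{\omega_j^{n-2}}{(n-2)!}\longrightarrow0.
\end{equation}

Apply Uhlenbeck's compactness theorem on $(U,\kappa)$ (\cite[Theorem 5.2]{UY}; see also \cite[Theorem 2.17]{Sib}). The bubbling set is empty, because the energy tends to zero. After passing to a subsequence, there are a unitary flat bundle $E_\infty$ on $U$ and isometries $u_j:E_\infty\to(E,h_j)$, defined on an exhaustion of $U$, with the following property. The pulled back Chern connections converge to the flat connection weakly in $W^{1,p}_{\rm loc}$ for some $p>2n$, and hence locally uniformly.

Fix a smooth metric $h$ on $E$. Let $v_j=\log\tr(h_j^{-1}h)$, so that $e^{v_j}$ is the squared norm of $u_j$ as a map to $(E,h)$. Multiplying $h_j$ by a constant, we may assume that each of the sets $\{v_j\leq0\}$ and $\{v_j\geq0\}$ contains at least half of the volume of $U_0$. The Bochner formula gives
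\begin{equation}\label{bochner}
 \Delta_{\omega_j}v_j\geq-C(1+\tr_{\omega_j}\kappa)\qquad\text{on }\hat X,
\end{equation}
and the right-hand side is bounded in $L^1(\omega_j^n)$ for cohomological reasons. Put $s=(n-1)/2n$. Multiply \eqref{bochner} by the nonnegative function $\int_0^{v_j^+}(1+t)^{2s-2}\,dt$, which is at most $n$, and integrate by parts. This gives
\begin{equation}
 \int_{\hat X}\big|\nabla(1+v_j^+)^s\big|_{\omega_j}^2\,\omega_j^n\leq C.
\end{equation}
Since $v_j^+=0$ on half of $U_0$, the Sobolev-Poincar\'e inequality on $(U_l,\kappa)$ bounds $v_j^+$ in $L^1(U_l)$ for each $l$. By \eqref{bochner} and the mean value inequality, the $v_j$ are locally uniformly bounded above on $U$.

Thus the $u_j$ are locally bounded, and they solve Cauchy-Riemann equations whose coefficients converge locally uniformly. By elliptic estimates, a subsequence converges locally uniformly to a holomorphic map $u$. It is nonzero, because $|u_j|\geq1$ on half of $U_0$.
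\end{proof}

Let $\rho:\pi_1(U)\to\mathrm U(n)$ be the monodromy of $E_\infty$. The next lemma is a case of Kashiwara's quasi-unipotency theorem (\cite{Kas}); we include a direct proof.

\begin{lemma}\label{monodromy}
Every point of $\hat X$ has a neighborhood $O$ such that $\rho$ has finite image on $\pi_1(O\cap U)$.
\end{lemma}

\begin{proof}
The local fundamental groups are generated by commuting meridians of the $D_i$. Let $M_i$ be the image of a meridian of $D_i$, defined up to conjugation. Since $M_i$ is unitary, it suffices to show that its eigenvalues are roots of unity. Put $m_{ij}=D_i\cdot D_j\cdot\kappa^{n-2}$. Then $m_{ij}\geq0$ for $i\neq j$, and \eqref{negative} gives
\begin{equation}\label{dominant}
 \sum_{j\neq i}a_jm_{ij}<-a_im_{ii}.
\end{equation}

Suppose that some eigenvalue has infinite order. Choose a group homomorphism $\phi:\mathbb C^*\to\R$ which does not vanish on it. Let $R>0$ be the maximum of $|\phi(z)|/a_i$ over all $i$ and all eigenvalues $z$ of $M_i$, and fix a pair $(i,z)$ attaining it. Let $O_i$ be a tubular neighborhood of $D_i$ adapted to the other components. The meridian of $D_i$ is central in $\pi_1(O_i\cap U)$. So the $z$-eigenspace $L$ of $M_i$ is a representation of this group, say of dimension $e$.

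The class $\phi\circ\det_L\in H^1(O_i\cap U,\R)$ has residue $e\phi(z)$ along $D_i$. Its residue along each component of $D_j\cap O_i$, $j\neq i$, has absolute value at most $eRa_j$. By the exact sequence of the pair $(O_i,O_i\cap U)$, the sum of all these divisors, weighted by their residues, vanishes in $H^2(O_i,\R)$. Restricting to $D_i$ and pairing with $\kappa^{n-2}$, we get
\begin{equation}
 eRa_i|m_{ii}|\leq eR\sum_{j\neq i}a_jm_{ij},
\end{equation}
which contradicts \eqref{dominant}.
\end{proof}

To pass from $\rho$ and $u$ to a torus we use three known results. The first follows from the product formula for dynamical degrees and the log-concavity of the relative degrees.

\begin{theorem}[\cite{DNT}]\label{product}
Let $\varphi:Z\dashrightarrow Z_0$ be a dominant meromorphic map of compact K\"ahler manifolds, and let $g$, $g_0$ be bimeromorphic self-maps with $\varphi\circ g=g_0\circ\varphi$. Then the multipliers of $g_0$ form a subfamily of those of $g$.
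\end{theorem}

\begin{theorem}[{\cite[Sections 3, 5 and Theorem 7.8]{Cam}}]\label{core}
Every compact K\"ahler manifold $Z$ has a canonical meromorphic fibration, its core, whose base has dimension $\dim Z$ only if $Z$ is of general type. If the base is a point, then the Albanese map of $Z$ is surjective with connected fibers, and every complex linear representation of $\pi_1(Z)$ has virtually abelian image.
\end{theorem}

\begin{theorem}[\cite{SS}]\label{extension}
Let $Y$ be a normal complex space of dimension at least three with isolated singularities. Then every holomorphic one-form on the smooth locus of $Y$ extends holomorphically to any resolution.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The group $\pi_1(U)$ is finitely generated, so every subgroup of finite index contains a characteristic subgroup $N$ of finite index. For such an $N$, let $U_N\to U$ be the associated Galois cover. By the Grauert-Remmert theorem, it extends uniquely to finite covers $X_N\to X$ and $Y_N\to Y$ by normal spaces. The complement of $U_N$ in $Y_N$ is finite. An automorphism commuting with $f$ preserves $B$. Hence it descends to $Y$, and it lifts to $U_N$, $X_N$ and $Y_N$.

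Let $Z_N\to X_N$ be an equivariant projective resolution which is biholomorphic over $U_N$. Then $Z_N$ is compact K\"ahler, and it is also a resolution of $Y_N$. A lift $g$ of $f$ to $Z_N$ has the same multipliers as $f$, by Theorem \ref{product}. Under either \ref{A} or \ref{B}, no nonempty proper subfamily of the multipliers has product one. So Theorem \ref{product} also shows that $Z_N$ has no $g$-equivariant meromorphic fibration whose base has dimension strictly between $0$ and $n$. Since $g$ has infinite order, $Z_N$ is not of general type. Hence the core of $Z_N$ is a point, for every $N$.

We claim that $H^0(Z_N,\Omega^1_{Z_N})\neq0$ for some $N$. By Selberg's lemma, we can choose $N$ so that $\rho(N)$ is torsion-free. If $\rho(N)$ is trivial, then $E_\infty$ becomes trivial on $U_N$, and Proposition \ref{flat} gives a nonzero holomorphic one-form on $U_N$. It extends to $Z_N$ by Hartogs' theorem and Theorem \ref{extension}.

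Otherwise $\rho(N)$ is infinite. Take a modification $Z'\to Z_N$, biholomorphic over $U_N$, which also maps holomorphically to $\hat X$. By Lemma \ref{monodromy}, a small loop around a boundary divisor of $U_N$ in $Z'$ has monodromy of finite order, and hence trivial monodromy. So $\rho|_N$ factors through $\pi_1(Z')=\pi_1(Z_N)$. By Theorem \ref{core}, the infinite group $\rho(N)$ is virtually abelian. Therefore some finite \'etale cover of $Z_N$ has $b_1>0$, and carries a nonzero holomorphic one-form. Shrinking $N$ proves the claim.

For this $N$, the Albanese map $a:Z_N\to A$ is an equivariant fibration onto a torus of positive dimension. Hence $\dim A=n$ and $a$ is bimeromorphic. The induced automorphism of $A$ has the same multipliers as $f$, so Lemma \ref{big} and Proposition \ref{structure}\ref{s2} apply to it. Big classes on a torus are K\"ahler, so $A$ has no periodic subvariety other than itself. Thus $a$ maps the invariant analytic set $Z_N\setminus U_N$ to a finite set, and it factors through a bimeromorphic morphism $Y_N\to A$.

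The union of the positive-dimensional components of the fibers of $Y_N\to A$ is a proper invariant analytic subset. If it were nonempty, its image in $Y$ would give a periodic subvariety $V\neq X$ meeting $U$, contrary to the definition of $B$. So $Y_N\to A$ is finite and bimeromorphic, and hence an isomorphism. The group $\Gamma=\pi_1(U)/N$ acts freely on $U_N$, and $Y=A/\Gamma$. The morphism $X\to Y$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{threefold}]
On a threefold, passing from $f$ to $f^{-1}$ exchanges $\lambda_1$ and $\lambda_2$. So one of the two maps satisfies \ref{A}. If $X$ is a simply connected Calabi-Yau threefold, then it is projective, $A$ is an abelian variety, and $X\to A/\Gamma$ is a crepant resolution of isolated singularities. By Oguiso's classification (\cite{Ogu96}; see also \cite{OS}), the two threefolds in the statement are the only simply connected Calabi-Yau threefolds arising in this way.
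\end{proof}

\begin{proof}[Proof of Corollary \ref{maxrank}]
By \cite[Section 4]{DS}, there are nef classes $c_1,\dots,c_n$ with $c_1\cdots c_n>0$ and homomorphisms $\chi_i:G\to\R$ with $g^*c_i=e^{\chi_i(g)}c_i$. Moreover, $(\chi_1,\dots,\chi_n)$ maps $G$ onto a full lattice in the hyperplane $\{\sum_i\xi_i=0\}\subset\R^n$.

The class $c=\sum c_i$ is nef and big, so $Cc-\omega$ and $C\omega-c$ are pseudoeffective for large $C$. Hence $\lambda_p(g)$ is the growth rate of $g^{k*}c^p\cdot c^{n-p}$. A nonzero monomial $c_1^{e_1}\cdots c_n^{e_n}$ of degree $n$ is $G$-invariant, so $\sum e_i\chi_i=0$, and this forces all $e_i$ to equal one. It follows that the multipliers of $g$ are the numbers $e^{\chi_i(g)}$.

A resonance for $g$ is therefore one of finitely many equations $\sum e_i\chi_i(g)=0$, with integers $e_i\geq0$ and $1\leq\sum e_i\leq n-1$. The $e_i$ are not all equal, so each equation defines a proper subspace of the hyperplane. A full lattice is not contained in a finite union of proper subspaces. So some $f\in G$ satisfies \ref{B}. Every element of $G$ commutes with $f$, and Theorem \ref{main} applies.
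\end{proof}

\end{document}
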